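# Embedded spheres of large prescribed mean curvature in the three-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sarnataro and Stryker found an embedded sphere of prescribed mean curvature $h$ in the round $S^3$ for generic $h$ with $|h|\le0.547$. Mazurowski and Zhou found a second one in the same range. We prove an existence theorem with no bound on the size of $h$ and no genericity assumption: it suffices that $|\nabla h|<2+h^2/2$. The theorem extends to all conformally round metrics. Without a gradient assumption, we replace $0.547$ by $0.76$. For $h\ge 0$ we replace it by $0.98$, or by $0.82$ for two spheres. Finally, every $\frac12$-pinched three-sphere contains an embedded sphere of every constant mean curvature.

## 1. Introduction

All metrics and prescribing functions are smooth. The mean curvature $H=\operatorname{div}\nu$ is the sum of the principal curvatures. An **$h$-sphere** in $(S^3,g)$ is a smoothly embedded two-sphere $\partial\Omega$, together with the outer normal $\nu$ of $\Omega$, such that $H=h$. It is a critical point of
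$$\mathcal A^h(\Omega)=P(\Omega)-\int_\Omega h,$$
where $P$ denotes perimeter.

### Previous results

Sarnataro and Stryker [SS] proved that minimizers of $\mathcal A^h$ over isotopies are $C^{1,1}$, and that this regularity is optimal. They deduced two existence theorems:

* The round unit sphere contains an $h$-sphere for an open dense set of functions with $|h|\le 0.547$. This set includes the positive ones.
* Metrics near the round one admit a $c$-sphere for all small constants $c$.

Mazurowski and Zhou [MZ] obtained two $h$-spheres in the round sphere when $|h|<h_0$ and $h$ is positive or has an admissible zero set. Here $h_0\approx0.547$ solves $(4\pi+2\pi^2h_0)(1+h_0^2/4)=8\pi$. To my knowledge this is the best previous result of its kind.

Outside the small regime, Cheng–Zhou [CZ] (constant $h$) and Gao–Zhu [GZ] (variable $h$) construct spheres under curvature conditions like (1.1) below. Their spheres are only known to be branched immersions. For large mean curvature there are also perturbative and degree-theoretic results [Ye, PX, RS].

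Rosenberg and Smith [RS] conjectured that every positively curved $S^3$ contains a $c$-sphere for every constant $c>0$. Torralbo's Berger spheres [T] show that some further hypothesis is needed; see [MZ, §1.1].

### New results

**Theorem A.** *Let $g$ be conformal to the round metric on $S^3$. Suppose that*
$$q(v):=\operatorname{Ric}(v,v)+\tfrac12h^2+dh(v)>0\quad\text{for every unit tangent vector }v.\tag{1.1}$$
*Then $(S^3,g)$ contains an $h$-sphere of Morse index one. It minimizes $\mathcal A^h$ among all smooth domains whose boundary is nonempty and has mean curvature $h$.*

For the round metric, (1.1) reads
$$|\nabla h|<2+\tfrac12h^2 .$$
If we write $h=2\cot R$ with $R:S^3\to(0,\pi)$, this says exactly that $|\nabla R|<1$. In particular, every compact interval is the range of some $h$ covered by the theorem.

The next theorem assumes nothing about the derivatives or the zero set of $h$.

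**Theorem B.** *The round unit sphere contains an $h$-sphere in each of these cases:*

1. $|h|\le0.76$;
2. $0\le h\le0.98$;
3. $h>0$ *and* $\max h\le1.18\min h$.

*It contains at least two $h$-spheres in each of these cases:*

4. $0\le h\le0.82$;
5. $(4\pi+\|h\|_{L^1})(1+\|h\|_\infty^2/4)<8\pi$.

The two spheres have different images unless $h$ vanishes on a minimal sphere. Case 5 contains every $h$ with $|h|<h_0$.

**Theorem C.** *Let $(S^3,g)$ have sectional curvature $\frac14<\delta\le K\le1$. Then it contains a $c$-sphere for every constant $c>0$ with $c^2>4-8\delta$. In particular, if $\frac12\le K\le1$, it contains a $c$-sphere for every $c>0$.*

Thus the Rosenberg–Smith conjecture holds for $\frac12$-pinched metrics. By Theorem A it also holds for conformally round metrics, even assuming only $\operatorname{Ric}\ge0$.

We do not decide whether every $h$ on the round sphere admits an $h$-sphere; [MZ] expects counterexamples. For two spheres, if only a bound on $|h|$ is known, case 5 removes the admissibility hypothesis of [MZ] but does not enlarge $h_0$.

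### Method

For Theorem A we use min-max with no topological constraint. The resulting surface may touch itself. The main step is to show that it has index one as an immersion, that is, even for variations that push touching sheets through each other. Conformal test functions then force it to be an embedded sphere.

That last step adapts arguments of Hersch, Li–Yau, El Soufi–Ilias and Souam [He, LY, EI, So]. Sweepouts by parallel sets are used for the area functional in [MN, Z1]. Theorem B sharpens the energy comparison of [SS] and uses the Lusternik–Schnirelmann argument of [MZ]. Theorem C is proved by showing that the spheres of [CZ] are embedded.

## 2. Preliminaries

Write $M=(S^3,g)$. We have $\mathcal A^{-h}(M\setminus E)=\mathcal A^h(E)+\int_Mh$. So the problem is symmetric under $h\mapsto-h$, and so is (1.1).

By the isoperimetric inequality there are $v_0,c_0>0$, depending on $g$ and $h$, with $v_0<|M|$ and
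$$\mathcal A^{\pm h}(E)\ge c_0|E|^{2/3}\quad\text{whenever }|E|\le v_0.\tag{2.1}$$

For a closed immersed surface $\Sigma$ with $H=h$, the second variation of $\mathcal A^h$ is
$$Q(\varphi)=\int_\Sigma|\nabla\varphi|^2-\big(|A|^2+\operatorname{Ric}(\nu,\nu)+\partial_\nu h\big)\varphi^2=\int_\Sigma|\nabla\varphi|^2-\big(|\mathring A|^2+q(\nu)\big)\varphi^2 .$$
Here $\mathring A$ is the trace-free second fundamental form. *Index* always means the index of $Q$ on functions on the abstract surface $\Sigma$.

### Density and Willmore energy

The following version of the Li–Yau inequality is proved by Simon's method [Si].

**Lemma 2.1.** *Suppose $K\le1$ and $\operatorname{inj}(M)\ge\pi$. Let $\Sigma$ be a closed $C^{1,1}$ immersed surface, or a closed branched immersed surface with bounded mean curvature. Then its density at every point $x$ satisfies*
$$4\pi\,\Theta(x)\le\int_\Sigma(1+H^2/4).$$

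*Proof.* Let $r=\operatorname{dist}(x,\cdot)$, $t=\langle\nabla r,\nu\rangle$ and $X=\phi(r)\nabla r$, with $\phi\ge0$. On $\{0<r<\pi\}$, Hessian comparison gives
$$\operatorname{div}_\Sigma X\ge\phi'(1-t^2)+\phi\cot r\,(1+t^2).$$

On $[\varepsilon,\pi)$ take $\phi=\cot(r/2)$. The right side is then $-1+\phi^2t^2$, so
$$\operatorname{div}_\Sigma X-H\langle X,\nu\rangle\ge-1-H^2/4 .$$

On $[0,\varepsilon]$ take $\phi=k\sin r$ with $k=1/(2\sin^2(\varepsilon/2))$, which makes $\phi$ continuous. There $\operatorname{div}_\Sigma X\ge2k\cos r$. So this region contributes at least $4\pi\Theta(x)-o(1)$ to $\int_\Sigma(\operatorname{div}_\Sigma X-H\langle X,\nu\rangle)$ as $\varepsilon\to0$.

Finally cut $X$ off between $r=\pi-2\sigma$ and $r=\pi-\sigma$. Since $\phi=O(\sigma)$ there, the error is at most a constant times the area of $\Sigma$ in that shell. This tends to zero with $\sigma$. For almost every $\varepsilon$ the total integral vanishes, by the first variation formula. Let $\sigma\to0$ and then $\varepsilon\to0$. ∎

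Now let $g$ be conformally round. For a smooth closed connected oriented immersed surface of genus $\gamma$, the Gauss equation gives
$$W:=\int_\Sigma\big(K(T\Sigma)+H^2/4\big)=4\pi(1-\gamma)+\tfrac12\int_\Sigma|\mathring A|^2.\tag{2.2}$$
The right side is conformally invariant. Hence $W$ equals $\int(1+H^2/4)$ computed in the round metric, and it is Möbius invariant. By Lemma 2.1, **a closed immersed surface with $W<8\pi$ is connected and embedded.** In the round metric this also applies to $C^{1,1}$ immersions.

**Lemma 2.2.** *Let $g$ be conformally round and let $h_j\to h$ smoothly. Let $\Sigma_j$ be $h_j$-spheres with bounded area and $\int|\mathring A|^2\le8\pi-\varepsilon$, for a fixed $\varepsilon>0$. Then a subsequence converges smoothly to an $h$-sphere.*

*Proof.* Suppose $\max|A_j|$ is unbounded, and rescale at the maximum points. By elliptic estimates, a subsequence converges in the pointed smooth sense to a complete, oriented, nonflat minimal immersion in $\mathbb R^3$. By scale invariance, the limit satisfies $\int|A|^2=\int|\mathring A|^2<8\pi$. By Osserman's theorem [O], a finite value of $\int|A|^2$ on such a surface is a positive multiple of $8\pi$. This is a contradiction.

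So curvature and area are bounded. The compactness theorem for immersions [La, Br] and elliptic estimates give a smooth limit immersion of $S^2$ with $H=h$. By (2.2) it has $W<8\pi$, so it is embedded. ∎

### Almost embedded boundaries

An *almost embedded boundary* consists of a nonempty closed surface $\Sigma$, a $C^{1,1}$ immersion $f:\Sigma\to M$ with unit normal $\nu$, and a set $\Omega$ with $\partial[\Omega]=f_\#[\Sigma]$. We require that $f$ be locally a union of weakly ordered graphs whose normals alternate. The *touching set* consists of the points lying on more than one sheet. Off this set, $\nu$ is the outer normal of $\Omega$. We write $|\Sigma|$ for the area counted with multiplicity.

We may take $\Omega$ to be a union of components of $M\setminus f(\Sigma)$. Let $d$ be the distance to $f(\Sigma)$, taken with a negative sign in $\Omega$. Put
$$F(y,\tau)=\exp_{f(y)}(\tau\nu(y)).$$
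Then
$$\text{every }x\in M\text{ equals }F(y,d(x))\text{ for some }y\in\Sigma.\tag{2.3}$$
Indeed, consider a point of $f(\Sigma)$ nearest to $x$. If one sheet passes through it, then $\nu$ is the outer normal there. If several do, both unit normals occur.

## 3. Proof of Theorem A

A *sweepout* is an $L^1$-continuous path $E_t$ from $\varnothing$ to $M$ with bounded perimeter and no concentration of mass:
$$\lim_{r\to0}\,\sup_{t,x}P(E_t;B_r(x))=0 .$$

**Theorem 3.1** (Zhou–Zhu [ZZ]; Zhou [Z2, Theorem 1.7 and §1.3]). *There is an open dense set $\mathcal S(g)\subset C^\infty(M)$ with the following property. If $h\in\mathcal S(g)$ and $\int_Mh\ge0$, there is a smooth almost embedded boundary $(\Sigma,\Omega)$ with $H=h$, whose touching set has zero area, such that*
$$\mathcal A^h(\Omega)\le\sup_t\mathcal A^h(E_t)\quad\text{for every sweepout }E_t.\tag{3.1}$$

This is [Z2, Theorem 1.7] applied to paths from $\varnothing$ to $M$. Its nontriviality hypothesis follows from (2.1). The discretization and interpolation theorems of [Z2, §1.3] show that all sweepouts in the above sense are admissible competitors.

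**Lemma 3.2.** *Assume (1.1). Let $(\Sigma,\Omega)$ be a smooth almost embedded boundary with $H=h$ whose touching set has zero area. Then $\Omega_t=\{d<t\}$, for $t$ in a large compact interval, is a sweepout. Moreover,*
$$\sup_{|t|\ge\delta}\mathcal A^h(\Omega_t)<\mathcal A^h(\Omega)\quad\text{for every }\delta>0 .$$

*Proof.* Passing to complements and replacing $h$ by $-h$ exchanges the signs of $t$. So it suffices to treat $t\ge0$.

Let $J(y,\tau)$ be the area Jacobian of $F(\cdot,\tau)$. It is also the volume Jacobian of $F$. Let
$$\ell(y)=\sup\{\tau\ge0:d(F(y,\tau))=\tau\}$$
be the cut distance. It is positive off the touching set, and $J>0$ for $0\le\tau<\ell(y)$. The map $F$ is injective on the set where $y$ is not a touching point and $0<\tau<\ell(y)$. By (2.3) and the area formula, for open $U\subset M$,
$$\int_{\Omega_t\setminus\Omega}h=\int_\Sigma\int_0^{\min(t,\ell)}(h\circ F)J\,d\tau\,dy,\qquad P(\Omega_t;U)\le\int_{\{\ell\ge t,\ F(\cdot,t)\in U\}}J(y,t)\,dy.\tag{3.2}$$
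This gives $L^1$-continuity and bounded perimeter.

The measures $F(\cdot,t)_*(J\,dy)$ have no atoms, by the area formula. They depend weakly continuously on $t$ in a compact interval. A concentrating sequence would produce an atom in one of them, so there is no concentration of mass.

Let $H_\tau=\partial_\tau\log J$ be the mean curvature of the parallel surface, and put $m=H_\tau-h\circ F$. For $0\le\tau<\ell(y)$, the Riccati equation gives
$$\partial_\tau m\le-\tfrac12H_\tau^2-\operatorname{Ric}(\partial_\tau F,\partial_\tau F)-dh(\partial_\tau F)=-\tfrac12(H_\tau+h\circ F)\,m-q(\partial_\tau F).$$
Since $m(y,0)=0$ and $q>0$, we get $m<0$ for $0<\tau<\ell(y)$. By (3.2) we have $P(\Omega_t)\le\int_\Sigma J(y,\min(t,\ell))\,dy$. Since $P(\Omega)=|\Sigma|$, it follows that
$$\mathcal A^h(\Omega_t)-\mathcal A^h(\Omega)\le\int_\Sigma\int_0^{\min(t,\ell)}mJ\,d\tau\,dy .$$
The right side is negative for $t>0$ and nonincreasing in $t$. ∎

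**Proposition 3.3.** *Under (1.1), the surface of Theorem 3.1 is connected and has index one.*

*Proof.* The indicator function of each component has $Q<0$. So it suffices to show that the index is at most one.

Suppose not. In a two-dimensional negative subspace choose $\varphi\ne0$ that is $Q$-orthogonal to $1$. Then $Q(t+s\varphi)<0$ for all $z=(t,s)\ne0$. For small $z$, put $\psi_z=t+s\varphi$ and consider the immersion $f_z(y)=F(y,\psi_z(y))$.

The sheets of $f_z$ may cross, so we count the enclosed region with multiplicity. Define the integer-valued function
$$u_z=1_\Omega+N_z^+-N_z^-,\qquad N_z^\pm(x)=\#\{(y,\tau):F(y,\tau)=x,\ 0<\pm\tau<\pm\psi_z(y)\}.$$
Near $\tau=0$, the map $F$ is an orientation-preserving local diffeomorphism. Hence $z\mapsto u_z$ is $L^1$-continuous and $\partial(u_z[M])=(f_z)_\#[\Sigma]$. In particular, $|Du_z|$ is bounded by the area measure of $f_z$.

The function
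$$a(z):=\operatorname{Area}(f_z)-\int_Mhu_z=\operatorname{Area}(f_z)-\int_\Omega h-\int_\Sigma\int_0^{\psi_z}(h\circ F)J$$
is smooth, and $a(z)=\mathcal A^h(\Omega)+\frac12Q(\psi_z)+O(|z|^3)$. So for small $\delta>0$,
$$\max_{|z|=\delta}a(z)<\mathcal A^h(\Omega).$$

Now let $E_z=\{u_z\ge1\}$. We have
$$u_z=\sum_{k\ge1}1_{\{u_z\ge k\}}-\sum_{k\le0}1_{\{u_z<k\}},\qquad |Du_z|(M)=\sum_{k\in\mathbb Z}P(\{u_z\ge k\}),$$
the second identity being the coarea formula. Therefore
$$a(z)\ge\mathcal A^h(E_z)+\sum_{k\ge2}\mathcal A^h(\{u_z\ge k\})+\sum_{k\le0}\mathcal A^{-h}(\{u_z<k\}).$$
Each set in the two sums has volume at most $\|u_z-1_\Omega\|_{L^1}$. For small $\delta$, all terms of the sums are thus nonnegative by (2.1). Hence $\mathcal A^h(E_z)\le a(z)$.

The family $E_z$ is $L^1$-continuous, because $|1_{E_z}-1_{E_{z'}}|\le|u_z-u_{z'}|$. Its perimeter measures are bounded by the area measures of the immersions $f_z$, so they are bounded and do not concentrate. By (2.3), up to null sets,
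$$E_{(\delta,0)}=\Omega\cup F(\Sigma\times(0,\delta))=\Omega_\delta,\qquad E_{(-\delta,0)}=\Omega\setminus F(\Sigma\times(-\delta,0))=\Omega_{-\delta}.$$

Follow $\Omega_t$ for $t\le-\delta$, then $E_z$ along a semicircle $|z|=\delta$, then $\Omega_t$ for $t\ge\delta$. By Lemma 3.2 this is a sweepout with $\sup\mathcal A^h<\mathcal A^h(\Omega)$. This contradicts (3.1). ∎

**Lemma 3.4.** *Let $g$ be conformally round and assume (1.1). A closed connected two-sided immersion $f:\Sigma\to M$ with $H=h$ and index one is an embedded sphere, and*
$$\int_\Sigma|\mathring A|^2+\int_\Sigma q(\nu)\le8\pi.\tag{3.3}$$

*Proof.* Let $\varphi_1>0$ be the first eigenfunction of $Q$. Then $Q\ge0$ on its $L^2$-orthogonal complement.

Let $\psi:\Sigma\to S^n\subset\mathbb R^{n+1}$ be a conformal immersion into a round unit sphere. Hersch's balancing lemma [He, LY] gives a Möbius transformation $T$ with $\int_\Sigma\varphi_1\,T\circ\psi=0$. Summing $Q\ge0$ over the coordinates of $T\circ\psi$ gives
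$$\int_\Sigma\big(|\mathring A|^2+q(\nu)\big)\le\int_\Sigma|\nabla(T\circ\psi)|^2=2\operatorname{Area}(T\circ\psi).\tag{3.4}$$

First take $\psi=f$, viewed as a map into the round $S^3$. Then $\operatorname{Area}(T\circ f)\le W$. By (2.2) and (3.4),
$$0<\int_\Sigma q(\nu)\le8\pi(1-\gamma).$$
So $\gamma=0$.

Now take $\psi$ to be a conformal diffeomorphism onto $S^2$. Then (3.4) becomes (3.3). By (2.2) we get $W<8\pi$, so $f$ is an embedding. ∎

*Proof of Theorem A.* We may assume $\int h\ge0$. Choose $h_j\in\mathcal S(g)$ with $\int h_j\ge0$ and $h_j\to h$ smoothly. For large $j$, the corresponding functions $q_j$ are bounded below by a constant $q_0>0$.

Theorem 3.1, Proposition 3.3 and Lemma 3.4 give $h_j$-spheres $\Sigma_j=\partial\Omega_j$ of index one with
$$\int_{\Sigma_j}|\mathring A|^2+q_0|\Sigma_j|\le8\pi .$$
By (2.2) we also have $4\pi\le W(\Sigma_j)\le C|\Sigma_j|$. So the areas are bounded above and below, and Lemma 2.2 gives a limiting $h$-sphere $\partial\Omega$. Its index is at most one by smooth convergence, and at least one because $Q(1)<0$.

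Finally, let $\Omega'$ be a smooth domain with nonempty boundary of mean curvature $h$. Apply (3.1) for $h_j$ to the sweepout that Lemma 3.2 associates with $\Omega'$. This gives
$$\mathcal A^{h_j}(\Omega_j)\le\mathcal A^h(\Omega')+\|h_j-h\|_{L^1}.$$
In the limit, $\mathcal A^h(\Omega)\le\mathcal A^h(\Omega')$. ∎

*Remark.* Lemma 3.4 fails if one only assumes $q\ge0$. On the round $S^3\subset\mathbb C^2$, take $h=|z_1|^2-|z_2|^2$, so that $|\nabla h|\le2$. The Clifford torus $\partial\{h>0\}$ has $H=h$ and Jacobi operator $\Delta+2$, so it has index one.

## 4. Proof of Theorem C

We use the following result of Cheng and Zhou [CZ, Theorem 1.2, its proof, and Proposition 5.1].

*If $c>0$ and $\operatorname{Ric}+\frac{c^2}2g>0$ on $S^3$, there is a nonconstant branched conformal immersion $u:S^2\to S^3$ of mean curvature $c$ for which the form*
$$\varphi\mapsto\int_{S^2}|\nabla\varphi|^2-\tfrac12|\nabla u|^2\Big(\tfrac{c^2}2+\operatorname{Ric}(\nu,\nu)\Big)\varphi^2$$
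*has index at most one.*

Balance the identity map of $S^2$ against the first eigenfunction of this form, as in (3.4). Since $\operatorname{Ric}\ge2\delta$, we obtain
$$(c^2/2+2\delta)\operatorname{Area}(u)\le8\pi .$$
By Klingenberg's theorem [K], a closed simply connected manifold with $\frac14<K\le1$ has injectivity radius at least $\pi$. So Lemma 2.1 gives, at every point,
$$\Theta\le\frac{(1+c^2/4)\operatorname{Area}(u)}{4\pi}\le\frac{c^2+4}{c^2+4\delta}<2 .$$
Branch points and multiple points have density at least two. Hence $u$ is an embedding. ∎

## 5. Proof of Theorem B

From now on the metric is round and $W=\int_\Sigma(1+H^2/4)$.

### 5.1 A volume estimate

Geodesic balls satisfy $|\partial B_r|=4\pi\sin^2r$ and $|B_r|=2\pi(r-\sin r\cos r)$. For $k\in\mathbb R$ put
$$E_k(r)=|\partial B_r|-k|B_r|,\qquad R(k)=\tfrac\pi2-\arctan\tfrac k2 .$$
Then $2\cot R(k)=k$ and $E_k'(r)=4\pi\sin^2r\,(2\cot r-k)$. So $E_k$ increases up to $R(k)$ and decreases afterwards. Its maximum is
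$$E(k)=4\pi\big(1-\tfrac k2R(k)\big).$$

**Lemma 5.1.** *If an almost embedded boundary has $a\le H\le b$ almost everywhere, then for every $k\ge0$,*
$$|\Sigma|-k|\Omega|\ge\frac W{4\pi}\min\{E_k(R(a)),E_k(R(b))\}.$$

*Proof.* We follow Heintze–Karcher [HK]. The map $F$ is Lipschitz, so it sends null sets to null sets. By (2.3), almost every $x\in\Omega$ therefore equals $F(y,-\tau)$, where $\tau=|d(x)|$ and $\nu$ is differentiable at $y$.

The ball $B_\tau(x)$ misses the surface, so the principal curvatures at $y$ satisfy $\kappa_i\le\cot\tau$. With $R=R(H(y))$, this gives $\tau\le R$. The Jacobian of $F$ at $(y,-\tau)$ is
$$\prod_{i=1}^2(\cos\tau-\kappa_i\sin\tau)\le\frac{\sin^2(R-\tau)}{\sin^2R}.$$
The area formula now gives $|\Omega|\le\int_\Sigma|B_R|/|\partial B_R|$. Since $4\pi/|\partial B_R|=1+H^2/4$,
$$|\Sigma|-k|\Omega|\ge\frac1{4\pi}\int_\Sigma(1+H^2/4)\,E_k(R(H)).$$
On any interval, $E_k$ attains its minimum at an endpoint. ∎

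### 5.2 Case 3

First suppose that $h\in\mathcal S(g)$ and $0<a\le h\le b\le1.181a$. Take $(\Sigma,\Omega)$ from Theorem 3.1. Apply (3.1) to concentric balls, and Lemma 5.1 with $k=b$. With $R=R(a)$, we get
$$E(a)\ge\mathcal A^h(\Omega)\ge|\Sigma|-b|\Omega|\ge\frac W{4\pi}\big(E(a)-(b-a)|B_R|\big).$$

Since $R<\pi/2$,
$$|B_R|\le\frac{4\pi}{\cos R}\int_0^R\sin^2r\cos r\,dr=\frac2{3a}|\partial B_R| .$$
Equivalently, $a|B_R|\le2E(a)$. Hence $W\le4\pi/0.638<2\pi^2$.

Thus $\Sigma$ is connected and embedded. It is a sphere, because embedded surfaces of positive genus have $W\ge2\pi^2$ [MN]. Moreover $|\Sigma|\le2\pi^2$ and $\int|\mathring A|^2\le4\pi^2-8\pi<8\pi$.

Any $h$ in case 3 is a smooth limit of functions of the kind just treated. Lemma 2.2 completes this case. ∎

### 5.3 Min-max over spheres

In the remaining cases we may assume $\int h\ge0$. Let $\mathcal E$ be the space of domains bounded by smoothly embedded spheres, with the smooth topology. Let $\mathscr F$ be the sum of the varifold distance between boundaries and the $L^1$ distance between domains.

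Let $Z\subset X$ be finite cubical complexes and let $\Phi:X\to\mathcal E$ be continuous. The class $\Pi$ of $\Phi$ consists of the maps $x\mapsto\psi(1,x)(\Phi(x))$, where $\psi:[0,1]\times X\to\operatorname{Diff}(S^3)$ is continuous and equals the identity on $(\{0\}\times X)\cup([0,1]\times Z)$. Put
$$L(\Pi)=\inf_{\Psi\in\Pi}\max_X\mathcal A^h\circ\Psi .$$

**Theorem 5.2** (Wang–Zhou [WZ, Theorem 2.4 and Lemmas 1.11, 1.14, 1.17], building on [SS]). *Let $h$ be smooth and suppose $L(\Pi)>\max\{0,\max_Z\mathcal A^h\circ\Phi\}$. Let $\Psi_i\in\Pi$ be a minimizing sequence. After passing to a subsequence, there are $x_i\in X$ such that $\Psi_i(x_i)$ converges in $\mathscr F$ to an almost embedded boundary $(\Sigma,\Omega)$ with*
$$|\Sigma|-\int_\Omega h=L(\Pi).$$
*Off the touching set, $\Sigma$ is smooth and $H=h$. On the touching set, $H=0$ almost everywhere.*

The following elementary genus bound requires no assumption on $h$.

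**Lemma 5.3.** *If $\Omega_j\in\mathcal E$ converge in $\mathscr F$ to a domain $\Omega$ with smooth connected embedded boundary $\Sigma$, taken with multiplicity one, then $\Sigma$ is a sphere.*

*Proof.* Identify a tubular neighbourhood of $\Sigma$ with $\Sigma\times(-\rho,\rho)$. By the coarea formula, choose $\tau_j\in(\rho/2,\rho)$ so that the slices $\Sigma\times\{\pm\tau_j\}$ meet $\partial\Omega_j$ transversally in length $o(1)$, and meet $\Omega_j\triangle\Omega$ in area $o(1)$.

Let $S_j=\partial\Omega_j\cap(\Sigma\times[-\tau_j,\tau_j])$. Let $p_j:S_j\to\Sigma$ be the projection, and put $n_j(y)=\#p_j^{-1}(y)$. For $y$ outside a set of area $o(1)$, exactly one end of the fibre over $y$ lies in $\Omega_j$, so $n_j(y)\ge1$. Varifold convergence and the area formula give $\int_\Sigma n_j\to|\Sigma|$. Hence $n_j=1$ outside a set of area $o(1)$.

Suppose $\Sigma$ has positive genus. Choose two annuli foliated by simple closed curves $\alpha_s$ and $\beta_t$, such that $\alpha_s$ meets $\beta_t$ transversally in exactly one point $y(s,t)$. The set $p_j(\partial S_j)$ has length $o(1)$. By Sard's theorem, for large $j$ we can therefore choose $(s,t)$ so that:

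* both curves avoid $p_j(\partial S_j)$ and are transverse to $p_j$;
* $y(s,t)$ is a regular value of $p_j$ with exactly one preimage.

Then $p_j^{-1}(\alpha_s)$ and $p_j^{-1}(\beta_t)$ are closed one-manifolds in the sphere $\partial\Omega_j$ that meet transversally exactly once. This is impossible. ∎

Consequently, **a limit in Theorem 5.2 with $W<8\pi$ is an $h$-sphere.**

Now take $X=S^3\times[\varepsilon,\pi-\varepsilon]$, with $Z=\partial X=Z_-\cup Z_+$, and $\Phi(p,r)=B_r(p)$. Let $L_4$ be the min-max value of this family. For $p\in S^3$, let $\Pi_p$ be the class of the path $r\mapsto B_r(p)$ relative to its endpoints.

For small $\varepsilon$, every path from $\Phi(Z_-)$ to $\Phi(Z_+)$ contains a domain of volume $v_0$. By (2.1), the maximum of $\mathcal A^h$ along it is at least $c_0v_0^{2/3}$. Since $\int h\ge0$, we may also arrange that $\mathcal A^h<c_0v_0^{2/3}$ on $\Phi(Z)$. So Theorem 5.2 applies to all these classes.

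We will use the following observation.

> $(*)$ Let $\gamma$ be a path in $X$ from $Z_-$ to $Z_+$. Deform $\Phi\circ\gamma$ by isotopies that are trivial at its endpoints. For any $p$, the result becomes a member of $\Pi_p$ after attaching paths in $\Phi(Z)$ at both ends.

To see this, write $\Phi(x)=G(x)(B_{\pi/2}(1))$, where $G(p,r)$ is a Möbius dilation followed by left multiplication by the unit quaternion $p$. Since $X$ is simply connected, there is a homotopy $\gamma_s$ with fixed endpoints from the segment $\gamma_0=\{p\}\times[\varepsilon,\pi-\varepsilon]$ to the extended path. Use the isotopies $G(\gamma_s)G(\gamma_0)^{-1}$, followed by the given ones.

The attached paths do not change the maximum of $\mathcal A^h$. So $L_1:=L(\Pi_p)$ is independent of $p$, and
$$L_1\le\max_r\mathcal A^h(B_r(p))\ \text{ for every }p,\qquad L_1\le L_4\le\max_{p,r}\mathcal A^h(B_r(p)).\tag{5.1}$$

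### 5.4 Energy estimates

Let $(\Sigma,\Omega)$ be any limit given by Theorem 5.2. In cases 1 and 2 we take it at level $L_1$. In cases 4 and 5 it may be at level $L_1$ or $L_4$. We show that $W<8\pi$.

By (5.1), there is a ball $B=B_r(p)$ with
$$|\Sigma|\le|\partial B|+\int_\Omega h-\int_Bh.\tag{5.2}$$
At level $L_1$, we may choose the centre $p$ after $\Omega$ is known.

**Case 1.** Let $c=0.76$. The values of $|\Omega\triangle B_{\pi/2}(\pm p)|$ add up to $2\pi^2$. So we can choose $p$ with $|\Omega\triangle B_{\pi/2}(p)|\le\pi^2$. Then
$$|\Omega\triangle B_r(p)|\le\pi^2+\big||B_r|-\pi^2\big|=\max\{|B_r|,|B_{\pi-r}|\}.$$
Hence (5.2) gives $|\Sigma|\le E(-c)<4\pi\cdot1.735$. Since $|H|\le c$,
$$W<4\pi\cdot1.1444\cdot1.735<8\pi .$$

**Case 2.** Let $b=0.98$. Choose $p$ with $|\Omega\setminus B_{\pi/2}(p)|\le|\Omega|/2$. Then (5.2) gives
$$|\Sigma|\le|\partial B_r|+b|\Omega\setminus B_r(p)|\le|\partial B_r|+\tfrac b2|\Omega|+b(\pi^2-|B_r|)_+ .$$
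The right side is largest for some $r\le\pi/2$. Therefore
$$|\Sigma|-\tfrac b2|\Omega|\le E(b)+\pi^2b=4\pi\big(1+\tfrac b2\arctan\tfrac b2\big)<4\pi\cdot1.224 .$$
For $k=b/2$ we have $E_k(R(0))>4\pi\cdot0.615$ and $E_k(R(b))>4\pi\cdot0.629$. Since $0\le H\le b$, Lemma 5.1 gives
$$W<4\pi\cdot1.224/0.615<8\pi .$$

**Case 4.** Let $b=0.82$ and $k=0.39$. By (5.2),
$$|\Sigma|\le|\partial B|+b|\Omega\setminus B|\le|\partial B|+k|\Omega|+(b-k)|S^3\setminus B| .$$
The complement of $B$ is also a ball, so $|\Sigma|-k|\Omega|\le E(-0.43)<4\pi\cdot1.384$. Both $E_k(R(0))$ and $E_k(R(b))$ exceed $4\pi\cdot0.693$. Lemma 5.1 gives
$$W<4\pi\cdot1.384/0.693<8\pi .$$

**Case 5.** As in [SS], (5.2) gives $|\Sigma|\le4\pi+\|h\|_{L^1}$. So $W<8\pi$ by hypothesis.

Thus all these limits are $h$-spheres. This proves cases 1 and 2, and gives one sphere in cases 4 and 5.

### 5.5 The second sphere

We follow the argument of [MZ]. It uses two facts.

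* **(a)** The class $\Phi_*[Z_-]\in H_3(\mathcal E;\mathbb Z_2)$ is nonzero. This follows from Hatcher's theorem [Ha]; see [MZ, Corollary 2.2].
* **(b)** For each $\Gamma\in\mathcal E$ there is $\eta>0$ with the following property [MZ, Theorem 2.14]. Let $Y$ be a three-dimensional cubical complex without boundary. If a continuous map $Y\to\mathcal E$ stays within $\mathscr F$-distance $\eta$ of $\Gamma$ and lifts to $\operatorname{Emb}(S^2,S^3)$, then it is null-homotopic.

Suppose that, in case 4 or 5, there is only one $h$-sphere, with domain $\Gamma$. By §5.4, every limit at level $L_1$ or $L_4$ equals $\Gamma$. In particular $L_1=L_4$. Since $\Gamma\notin\Phi(Z)$, we may shrink $\eta$ so that $\Phi(Z)$ is at distance greater than $\eta$ from $\Gamma$.

Let $\Psi_i$ be a minimizing sequence for $L_4$. Subdivide $X$ so that the image of each cell under $\Psi_i$ has $\mathscr F$-diameter less than $\eta/2$. Let $K_i$ be the union of the closed four-cells that contain a point $x$ with $\mathscr F(\Psi_i(x),\Gamma)\ge\eta$. Then $Z\subset K_i$, and $\Psi_i(K_i)$ is at distance at least $\eta/2$ from $\Gamma$.

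Suppose $K_i$ contains a path from $Z_-$ to $Z_+$ for infinitely many $i$. By $(*)$ and the equality $L_1=L_4$, these paths give a minimizing sequence in $\Pi_p$ that stays away from $\Gamma$. This contradicts Theorem 5.2.

So for large $i$, the component of $K_i$ containing $Z_-$ misses $Z_+$. Its mod 2 boundary is $Z_-+Y$, where $Y$ is a cycle made of faces of cells not in $K_i$. Hence $\Psi_i(Y)$ lies within distance $\eta$ of $\Gamma$.

The map $\Psi_i$ lifts to $\operatorname{Emb}(S^2,S^3)$, by composing its defining diffeomorphisms with $G$. By (b),
$$0=(\Psi_i)_*[Y]=(\Psi_i)_*[Z_-]=\Phi_*[Z_-].$$
This contradicts (a), and Theorem B is proved. ∎
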